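\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\newtheorem{property}{Property}[section]
\newtheorem{claim}{Claim}
\newenvironment{proof}[1]{\begin{trivlist}\item[]{\em Proof of #1:}}{\hfill$\Box$\end{trivlist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\title{Level sets of convex ground states stabilise\\ exactly up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the superlevel sets of the first Dirichlet eigenfunction $u$ of a convex domain in $\R^n$. Beck showed that in the plane they keep their shape, up to an absolute constant, as they shrink to the maximum. We prove that this remains true for $n\le5$ and is false for every $n\ge6$. In all dimensions we determine the axes of the intermediate level sets from the eigenvalues of the domain and of its hyperplane sections, and we prove the corresponding lower bound for the Hessian of $-\log u$.
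\end{abstract}

\section{Introduction}

Let $\Om\subset\R^n$, $n\ge2$, be a bounded convex domain with first Dirichlet eigenvalue $\la$ and eigenfunction $u$, normalised so that $0<u\le u(x^*)=1$. Since $u$ is log concave \cite{BL}, each set
\[
\Om_a=\{x\in\Om:u(x)\ge a\}
\]
is convex, and so is comparable to its John ellipsoid. We ask what the axes of these ellipsoids are, and whether their proportions can change as $a$ tends to $1$. The answer uses one length for each direction.

\begin{defn}
For a unit vector $e$, let $\mu(e)$ be the infimum over $s$ of the first Dirichlet eigenvalue of the $(n-1)$-dimensional section $\Om\cap\{x\cdot e=s\}$. Set
\[
L(e)=(\la-\mu(e))^{-1/2},\qquad \mathcal E=\{se:|e|=1,\ 0\le s\le L(e)\}.
\]
\end{defn}

Suppose that $n=2$ and that $\Om$ has least width $1$, attained in the direction $e_2$. Then $\mu(e_1)=\pi^2$, and $L(e_1)$ is comparable to the length scale $L$ of Jerison \cite{Je}. In this case the question is settled.

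\begin{thm}[Beck \cite{B2}, after \cite{Je}, \cite{GJ}]\label{thm:B}
For such a planar domain and $0<\eps\le\frac12$, the set $\Om_{1-\eps}$ is comparable, with absolute constants, to the coordinate rectangle centred at $x^*$ with sides $\sqrt\eps L$ and $\sqrt\eps$.
\end{thm}

For $n\ge3$, the intermediate level sets were known for a class of flat three dimensional domains (see \cite{B1}, \cite{B2}). Finding the axes of $\Om_{1/2}$ in general is posed as an open question in \cite[Section 4]{B3}. Our first result answers it in terms of $L(e)$, and extends one half of Theorem \ref{thm:B} to all dimensions. Write $Q(e)=\int(\pa_eu)^2/\int u^2$.

\begin{thm}\label{thm:all}
For all $n\ge2$ and all unit vectors $e$,
\begin{equation}\label{eqn:13}
Q(e)\le\la-\mu(e)\le3Q(e),
\end{equation}
and both constants are sharp. There is $C=C(n)$ such that, for $0<\eps\le\frac12$,
\[
x^*+C^{-1}\eps\,\mathcal E\subset\Om_{1-\eps}\subset x^*+C\sqrt\eps\,\mathcal E .
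\]
Moreover $-\pa_e^2\log u\ge C(n,a)^{-1}L(e)^{-2}$ in $\Om_a$, for each $0<a<1$.
\end{thm}

Thus $\mathcal E$ is within a factor $\sqrt3$ of an ellipsoid, and this ellipsoid is comparable to $\Om_{1/2}$. One would expect the inner inclusion to hold with $\sqrt\eps$ too. Our main results show that this depends on the dimension.

\begin{thm}\label{thm:five}
Let $n\le5$. Then $-\pa_e^2\log u\le C(a)L(e)^{-2}$ in $\Om_a$. There are absolute constants $C,\eps_0>0$ such that
\[
x^*+C^{-1}\sqrt\eps\,\mathcal E\subset\Om_{1-\eps}\subset x^*+C\sqrt\eps\,\mathcal E\qquad\text{for }0<\eps\le\tfrac12,
\]
and $C^{-1}L(e)^{-2}\le-\pa_e^2u\le CL(e)^{-2}$ in $\Om_{1-\eps_0}$.
\end{thm}

\begin{thm}\label{thm:six}
Let $n\ge6$. There is $C=C(n)$ such that, for every small $\eps>0$, one can find a centrally symmetric convex domain and unit vectors $e,e'$ with
\[
x^*+C^{-1}\sqrt\eps\,L(e')e'\in\Om_{1-\eps},\qquad x^*+C\eps^{\frac{n+1}{n+7}}L(e)e\notin\Om_{1-\eps}.
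\]
\end{thm}

The exponent $\frac{n+1}{n+7}$ exceeds $\frac12$ exactly when $n\ge6$. In these dimensions no dilate of $\Om_{1/2}$ is uniformly comparable to $\Om_{1-\eps}$. We do not determine the best power of $\eps$ in the inner inclusion for $n\ge6$, and we do not address the third derivative estimates of \cite{B2}.

We mention some related work. The first inequality in \eqref{eqn:13} is due to Beck \cite{B3}, who used eigenvalues of sections to bound the axes of $\Om_{1/2}$ from below. The form $Q$ also appears in the Faber--Krahn position of Faifman and Polterovich \cite{FP}. Andrews and Clutterbuck \cite{AC} proved that $-\pa_e^2\log u\ge\pi^2/\operatorname{diam}(\Om)^2$ throughout $\Om$. Further global improvements of log concavity are due to Crasta--Fragal\`a \cite{CF} and Lu--Tuerkoen \cite{LT}. These bounds do not distinguish between directions, and $L(e)$ can be far smaller than the diameter for every $e$. Our use of adapted shifts of Brownian paths follows Bismut \cite{Bi} and Borell \cite{Bo}. The thin domain limit in the last section is of the type studied in \cite{FS}.

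Section \ref{sec:strategy} describes the method and collects the tools. Theorems \ref{thm:all}, \ref{thm:five} and \ref{thm:six} are proved in Sections \ref{sec:all}, \ref{sec:five} and \ref{sec:six}.

\section{Strategy and ingredients of the proofs}\label{sec:strategy}

We regard the Dirichlet condition as an infinite convex potential $V$. By \eqref{eqn:w} below, the Hessian $H$ of $-\log u$ solves an equation with source $D^2V\ge0$. The sign of the source gives the lower bound on $H$. For the upper bound we show that the source contributes about $r^2D^2U_r$ at length scale $r$, where $U_r$ is an auxiliary convex function. The second differences of $U_r$ along the long axes are small on average. By convexity, a large second difference at one point persists on a set of definite size. These two facts bound $D^2U_r$ pointwise, and for $n\le5$ the bounds can be summed over $r$.

Call $V$ \emph{regular} if it is smooth and uniformly convex on $\R^n$ and its derivatives of order at least two are bounded. Let $u=e^{-w}$, with $\min w=0$, be the ground state of $-\Delta+V$, and let $\la$ be its eigenvalue. Then $H=D^2w$ is bounded and uniformly positive \cite{BL}, and the derivatives of $w$ grow at most polynomially. Put $d\nu=u^2dx/\int u^2$ and $\mathcal A=\Delta-2\nabla w\cdot\nabla$. Then
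\begin{equation}\label{eqn:w}
\Delta w-|\nabla w|^2=\la-V,\qquad\mathcal A\nabla w=-\nabla V,\qquad\mathcal AH=2H^2-D^2V .
\end{equation}
Let $P_t=e^{t\mathcal A}$, with symmetric kernel $k_t$ with respect to $\nu$. The associated diffusion is $dX=\sqrt2\,dB-2\nabla w(X)\,ds$. Its law is $\PP_x$ when started at $x$, and $\PP_\nu$ when stationary.

Given $\Om$, let $V_k$ be $|x|^2/k$ plus the mollification of $k\operatorname{dist}(x,\Om)^2$ at scale $1/k$. This is the standard penalisation. The eigenvalues converge, and the ground states converge uniformly, in $H^1$, and in $C^\infty_{loc}(\Om)$. By the Feynman--Kac formula the heat kernels converge and are dominated by the Gaussian kernel. We therefore work with regular potentials unless we say otherwise, and pass to the limit in the resulting inequalities.

Let $K_M=\{w\le M\}$. Choose coordinates so that the John ellipsoid of $K_1$ is
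\[
E=\{\|x\|\le1\},\qquad\|x\|^2=\sum x_j^2/L_j^2,\qquad L_1\le\dots\le L_n .
\]
Constants $c,C$ depend only on $n$ and on the level $M$ in use. Convexity gives $w\ge c\|x\|-C$. Hence
\begin{equation}\label{eqn:nu}
c\,1_{K_M}\,dx\le L_1\cdots L_n\,d\nu\le Ce^{-c\|x\|}dx .
\end{equation}
We write $A[v]=v\cdot Av$, and $\Pi_i$ for the projection onto $\operatorname{span}(e_{i+1},\dots,e_n)$. The following facts are known.

\begin{property}[The semigroup]\label{pr:P}
If $uf$ is log concave, then so is $uP_tf$ \cite{BL}. Since $w$ is convex, $|\nabla P_tf|\le t^{-1/2}\|f\|_\infty$, and Wang's Harnack inequality \cite{W}, \cite{BGL} holds:
\[
(P_tf(x))^q\le P_t(f^q)(y)\exp\frac{q|x-y|^2}{4(q-1)t}\qquad(f\ge0,\ q>1).
\]
By the Lyons--Zheng decomposition \cite{LZ}, $\E_\nu e^{p\cdot(X_t-X_0)}\le e^{t|p|^2}$ for $p\in\R^n$.
\end{property}

A \emph{variation} is an adapted, absolutely continuous process $\xi_s\in\R^n$ with $\xi_0$ and $\dot\xi$ square integrable. Its cost is $\mathcal C(\xi)=D^2V(X_s)[\xi_s]+\frac12|\dot\xi_s|^2$.

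\begin{property}[Variations]\label{pr:var}
Let $W(s,x)$ solve $\pa_sW+\Delta W-|\nabla W|^2=\la-V$ with $D^2W$ bounded. Let $dX=\sqrt2\,dB-2\nabla W\,ds$ and $H_s=D^2W(s,X_s)$. Then
\begin{equation}\label{eqn:ric}
\tfrac12\E\int_0^T|\dot\xi+2H_s\xi|^2=\E\Big(\int_0^T\mathcal C(\xi)+H_T[\xi_T]-H_0[\xi_0]\Big).
\end{equation}
If $F(X)=\sum p_k\cdot X_{s_k}$ is a finite sum with $s_k\le T$, then
\begin{equation}\label{eqn:var}
\E\Var(F\,|\,X_0)=\max_{\xi_0=0}\E\Big(2F(\xi)-\int_0^T\mathcal C(\xi)-H_T[\xi_T]\Big).
\end{equation}
If $\xi_0=\xi_T=0$, the expectation on the right is at most $\E\Var(F\,|\,X_0,X_T)$.
\end{property}

\begin{proof}{Property \ref{pr:var}}
The drift of $H_s$ is $2H_s^2-D^2V$, so It\^o's formula for $H_s[\xi_s]$ gives \eqref{eqn:ric}. Let $\xi_0=0$ and $Z=2^{-1/2}\int(\dot\xi+2H_s\xi)\cdot dB$. An infinitesimal shift of $B$ by $2^{-1/2}\int(\dot\xi+2H_s\xi)\,ds$ shifts $X$ by $\xi$. Bismut's integration by parts formula thus gives $\E(\Phi Z)=\E\,\pa_\xi\Phi$ for smooth Lipschitz functions $\Phi$ of finitely many $X_s$. So the expectation in \eqref{eqn:var} equals $\E(2FZ-Z^2)$. By martingale representation we can choose $\xi$ with $Z=F-\E(F|X_0)$, which proves \eqref{eqn:var}. If also $\xi_T=0$, then $Z$ is orthogonal to all functions of $(X_0,X_T)$, and the last assertion follows.
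\end{proof}

\section{Level set estimates in every dimension}\label{sec:all}

Theorem \ref{thm:all} follows from three propositions. For $0\le i<n$ write $x=(z,y)\in\R^i\times\R^{n-i}$. Let $\mu_i$ be the infimum over $y$ of the first eigenvalue of $-\Delta_z+V(\cdot,y)$, with $\mu_0=\min V$. Define $\mu(e)$ in the same way, using the hyperplanes normal to $e$.

\begin{prop}\label{prop:sec}
In any orthonormal coordinates, $\int|\nabla_yw|^2d\nu\le\la-\mu_i\le3\int|\nabla_yw|^2d\nu$.
\end{prop}

\begin{prop}\label{prop:ell}
We have $Q(e_j)\le CL_j^{-2}$ and $\la-\mu_i\le CL_{i+1}^{-2}$. For each $M$ there are $M'$ and $c$ such that $K_M+cE\subset K_{M'}$.
\end{prop}

We keep the notation $M'$ throughout. By \eqref{eqn:nu}, the last assertion implies that
\begin{equation}\label{eqn:half}
\text{every half-space that meets $K_M$ has $\nu$-measure at least $c$.}
\end{equation}

\begin{prop}\label{prop:low}
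For $x\in K_M$ and $v\in\R^n$ we have $H(x)[v]\ge c\|v\|^2$.
\end{prop}

\begin{proof}{Theorem \ref{thm:all}}
Using $u$ as a test function on each section gives $Q(e)\le\la-\mu(e)$. Since $V_k\to0$ uniformly on $\Om$, the quantity $\mu(e)$ for $V_k$ exceeds that for $\Om$ by at most $o(1)$. So Proposition \ref{prop:sec} gives the other half of \eqref{eqn:13}. Sharpness is shown at the end of Section \ref{sec:six}.

Integration by parts gives $2Q(e)=\int H[e]\,d\nu$. By Propositions \ref{prop:ell} and \ref{prop:low}, $Q(e)$ is comparable to $\|e\|^2$, so $\mathcal E$ is comparable to $E$. Proposition \ref{prop:low} is then the stated Hessian bound. It gives $w(x)\ge c\|x-x^*\|^2$ on $K_1$, which is the outer inclusion. The inner inclusion follows from $x^*+cE\subset K_{M'}$ and the convexity of $w$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sec}}

The first inequality follows by testing on sections. For the second we match gradients, as in the concavity maximum principle of Korevaar \cite{K}. Fix $y_0$. Let $e^{-\omega}$ be the ground state of $-\Delta_z+V(\cdot,y_0)$, with eigenvalue $\mu$, and let $\omega^*$ be the Legendre transform of $\omega$. Set
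\[
\Phi=x\cdot\nabla w-w-y_0\cdot\nabla_yw-\omega^*(\nabla_zw).
\]
Put $\zeta=\nabla\omega^*(\nabla_zw)$, $p=(\zeta,y_0)$ and $A=D^2\omega(\zeta)$. (If $i=0$, omit $\omega$ and take $\mu=V(y_0)$.) By \eqref{eqn:w},
\[
\mathcal A\Phi=\nabla V(x)\cdot(p-x)+\Delta w-\tr\big(A^{-1}(H^2)_{zz}\big).
\]
The first term is at most $V(p)-V(x)$. Since $(H^2)_{zz}\ge(H_{zz})^2$, the trace is at least $2\Delta_zw-\tr A$. The equations for $\omega$ and $w$ give $\tr A=\mu-V(p)+|\nabla_zw|^2$ and $-V(x)=\Delta w-|\nabla w|^2-\la$. Therefore
\[
\mathcal A\Phi\le\mu-\la+2\Delta_yw-|\nabla_yw|^2 .
\]
Now integrate, using $\int\mathcal A\Phi\,d\nu=0$ and $\int\Delta_yw\,d\nu=2\int|\nabla_yw|^2d\nu$. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:ell}}

We show by induction on $j$ that $\la-\mu(e_j)\le CL_j^{-2}$. The first two assertions then follow from Proposition \ref{prop:sec}. Let $y=\Pi_{j-1}x$. For $p\in E$, convexity gives $\nabla w(x)\cdot p\le1+\nabla w(x)\cdot x$. Taking $p=L_j\nabla_yw/|\nabla_yw|$, we get
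\begin{equation}\label{eqn:slow}
\tfrac12L_j|\nabla_yw|\le1+\sum_{l<j}|x_l\pa_lw|\qquad\text{when }|y|\le\tfrac12L_j .
\end{equation}
Let $\chi(y)$ be a standard cut-off for the ball $|y|\le\frac12L_j$. The quadratic form of $-\Delta+V-\la$ at $\phi u$ equals $\int|\nabla\phi|^2u^2$. Hence
\[
\int|\pa_l(\phi u)|^2\le\int|\nabla\phi|^2u^2+(\la-\mu(e_l))\int\phi^2u^2 .
\]
Take $\phi=x_l\chi$ with $l<j$. By \eqref{eqn:nu} and the induction hypothesis, $\int\chi^2x_l^2(\pa_lu)^2\le C\int\chi^2u^2$. Then \eqref{eqn:slow} gives $\int|\pa_j(\chi u)|^2\le CL_j^{-2}\int\chi^2u^2$. Testing with $\chi u$, the first eigenvalue $\tilde\la$ of $-\Delta-\pa_j^2+V$ is at most $\la+CL_j^{-2}$.

Let $\tilde u$ be the $L^2$-normalised ground state of this operator, and let $\tilde Q=\int(\pa_j\tilde u)^2$. Then $\tilde\la\ge\la+\tilde Q$. After rescaling $x_j$, Proposition \ref{prop:sec} gives $\tilde\la-\mu(e_j)\le6\tilde Q$. So $\la-\mu(e_j)\le6(\tilde\la-\la)\le CL_j^{-2}$, as required.

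For the last assertion, write $x=(z,y)\in\R^i\times\R^{n-i}$ and $f(y)=\|u(\cdot,y)\|_{L^2}$, with $f=u$ if $i=0$. This function is log concave by Pr\'ekopa's theorem, and
\[
f\Delta f\ge\int u\Delta_yu\,dz\ge-(\la-\mu_i)f^2 .
\]
Its second derivatives tangent to a level set are nonpositive, so its normal second derivative is at least $\Delta f$. Thus $|\nabla f|^2+(\la-\mu_i)f^2$ increases along the upward gradient flow of $f$. It follows that
\[
|\nabla f|\le CL_{i+1}^{-1}\max f\le CL_{i+1}^{-1}(L_1\cdots L_i)^{1/2}.
\]
Let $x\in K_M$, and suppose inductively that $w\le C$ on $x+cE\cap\operatorname{span}(e_1,\dots,e_i)$. Then $f^2\ge cL_1\cdots L_i$ at $\Pi_ix$, and hence also at $\Pi_ix\pm cL_{i+1}e_{i+1}$. As $u\le Ce^{-c\|\cdot\|}$, each of these two sections contains a point $x^\pm$ with $w(x^\pm)\le C$ and $\|x^\pm\|\le C$. Taking the convex hull gives the inductive statement for $i+1$, with new constants. \hfill$\Box$

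\subsection{Proof of Proposition \ref{prop:low}}

Let $\eta=H(x)[v]$. The derivative $\xi$ of $X$ with respect to its starting point, in the direction $v$, solves $\dot\xi=-2H\xi$. By \eqref{eqn:ric}, $\E_x|\xi_t-v|^2\le2t\eta$. Since $\pa_vP_t\phi(x)=\E_x\nabla\phi(X_t)\cdot\xi_t$, we obtain
\begin{equation}\label{eqn:low}
|v\cdot P_t\nabla\phi(x)|\le|\pa_vP_t\phi(x)|+\sqrt{2t\eta}\,\|\nabla\phi\|_\infty .
\end{equation}

Let $K=K_{M_1}$. The set $\{uP_t1_K\ge\frac12e^{-M_1}\}$ is convex and contains $K\cap\{P_t1_K\ge\frac12\}$, so its measure is at least $1-3\nu(K^c)$. If $M_1$ is a large constant, \eqref{eqn:half} shows that it contains $K_{M'}$. Thus $P_t1_K\ge c$ on $x+cE$, for all $t$.

We prove $|v_j|\le CL_j\sqrt\eta$ by downward induction on $j$. Let $v'=v-\Pi_jv$, which we may assume is nonzero, and set
\[
\phi(y)=\Big(1+\exp\Big(-\frac{v'\cdot y}{|v'|L_j}\Big)\Big)^{-1}.
\]
This function is log concave and $v\cdot\nabla\phi\ge0$. On $K$ we have $\phi\ge c$ and $v\cdot\nabla\phi\ge c|v'|/L_j$. So the left side of \eqref{eqn:low} is at least $c_1|v'|/L_j$, with $c_1$ independent of $t$.

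The convex functions $w$ and $w-\log P_t\phi$ lie between $0$ and $C$ on $x+cE$. Hence $|\pa_{v-v'}P_t\phi(x)|\le C\|v-v'\|\le C\sqrt\eta$, by the induction hypothesis. Also $|\pa_{v'}P_t\phi|\le|v'|/\sqrt t$. Taking $\sqrt t=2L_j/c_1$ in \eqref{eqn:low} gives $|v'|\le CL_j\sqrt\eta$. \hfill$\Box$

\section{Level set estimates near the maximum}\label{sec:five}

In this section we prove Theorem \ref{thm:five}. For a scale $r>0$ put
\[
t=r^2,\qquad\rho_j=\min(1,r/L_j),\qquad m(r)=\rho_1\cdots\rho_n .
\]
Then $\nu(B(x,r))\le Cm(r)$ for all $x$, and $\nu(K_{M'}\cap B(x,r))\ge cm(r)$ for $x\in K_M$. Call a point \emph{admissible} at scale $r$ if it is within $Mr$ of $K_M$. Since $M$ is arbitrary, we may enlarge it a bounded number of times.

\begin{lem}\label{lem:heat}
Let $x$ be admissible at scale $r$, and write $m=m(r)$.

(a) If $\Lambda=\sup_{s\le t}|X_s-x|^2+\sum_lL_l\int_0^t|\pa_lw(X_s)|\,ds$, then $\PP_x(\Lambda\ge Dt)\le Ce^{-cD}$.

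(b) For all $y$, $k_t(x,y)\ge cm^{-1}e^{-|x-y|^2/t}$ and $\|k_t(y,\cdot)\|_{L^2(\nu)}\le Cm^{-1/2}e^{|x-y|^2/2t}$.

(c) If $x\in K_M$, then $k_t(x,y)\le Cm^{-1}(1+|x-y|/r)^n$. If in addition $y$ is admissible, then $k_t(x,y)\le Cm^{-1}e^{-c|x-y|^2/t}$.
\end{lem}

\begin{proof}{Lemma \ref{lem:heat}}
Take $\bar x\in K_M$ within $Mr$ of $x$, and let $a_s=1/(4(s+t))$. By It\^o's formula,
\[
\exp\Big(a_s|X_s-\bar x|^2+\int_0^sa\,\big(4\nabla w(X)\cdot(X-\bar x)-2n\big)\Big)
\]
is a positive local martingale. Since $w\le M'$ on $\bar x+cE$, convexity gives $cL_l|\pa_lw(y)|\le M'+\nabla w(y)\cdot(y-\bar x)$. Doob's inequality now proves (a).

By (a) and H\"older's inequality, $\int k_{t/2}(x,\cdot)^{3/2}d\nu\ge cm^{-1/2}$. The Harnack inequality with $q=2$ and $f=k_{t/2}(x,\cdot)^{1/2}$ then gives the lower bound in (b). Integrating the Harnack inequality over a set $S\subset B(y,d)$ gives, with $q'$ conjugate to $q$,
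\begin{equation}\label{eqn:Lp}
\|k_t(y,\cdot)\|_{q'}\le\nu(S)^{-1/q}\exp\big(d^2/(4(q-1)t)\big).
\end{equation}
The case $q=2$, $S=B(\bar x,r)$ completes (b).

For (c), let $p=2+|x-y|^2/t$ and use $k_t(x,y)\le\|k_{t/2}(x,\cdot)\|_p\|k_{t/2}(y,\cdot)\|_{p'}$. Apply \eqref{eqn:Lp} to the two factors with $S=B(x,r/\sqrt p)$. This gives the first bound. For the second, let $d=|x-y|/2$ and split the integral $k_t(x,y)=\int k_{t/2}(x,\cdot)k_{t/2}(y,\cdot)\,d\nu$. Outside $B(y,d)$, use the first bound and (a) at $y$. Outside $B(x,d)$, use Cauchy--Schwarz, (b) at $y$, the first bound, and (a) at $x$.
\end{proof}

\begin{defn}
Let $G(y)=\exp(-10|\Pi_i(y-x)|^2/t)$, and let $\kappa$ be the top eigenvalue of $G^{1/2}P_tG^{1/2}$ on $L^2(\nu)$. Set $U^i_r(x)=-t^{-1}\log\kappa$ and $U_r=U_r^0$.
\end{defn}

Define $\alpha_1,\dots,\alpha_n>0$, depending on $r$, recursively by
\begin{equation}\label{eqn:alpha}
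\alpha_j\prod_{i<j}\max(\rho_i,\alpha_j/\alpha_i)=\rho_j^2 .
\end{equation}
Put $\gamma_j(r)=\alpha_j/\rho_j$ if $r\le L_j$, and $\gamma_j(r)=L_j^2/r^2$ if $r\ge L_j$. The left side of \eqref{eqn:alpha} increases with $\alpha_j$. By induction, $\alpha_j\le\alpha_{j-1}$, and $\alpha_j(Kr)\le K^2\alpha_j(r)$ for $K\ge1$. Hence $\gamma_j(Kr)\le K^2\gamma_j(r)$. The next estimate holds in every dimension.

\begin{prop}\label{prop:U}
There is $C_0=C_0(n,M)$ with the following property. For $x\in K_M$, $r\ge C_0L_1$ and each $j$, there is a vector $v_j$ with $\Pi_{j-1}v_j=L_je_j$, $\|v_j\|\le C$ and $r^2D^2U_r(x)[v_j]\le C\gamma_j(r)$.
\end{prop}

To relate this to $H$, let $\chi$ be piecewise linear and eventually constant, with $\chi(0)=0$. Set $F=\frac12\int\dot\chi\,v\cdot dX$ and $\mathcal D(\chi)=\frac12|v|^2\int\dot\chi^2-\Var_xF$. If $\chi$ is constant after time $T$, then \eqref{eqn:var} gives
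\begin{equation}\label{eqn:D}
\mathcal D(\chi)=\min_{\xi_0=0}\E_x\Big(\int_0^T\big(D^2V[\xi]+\tfrac12|\dot\xi-\dot\chi v|^2\big)+H(X_T)[\xi_T]\Big)\ge0 .
\end{equation}
For $I=[a,b]$ let $\chi_I$ be the symmetric tent of height $1$ on $I$. Define $h_I[v]$ like $\mathcal D(\chi_I)$, but with the variance conditioned on $(X_a,X_b)$. The conditional law of finitely many intermediate points is that of a Brownian bridge times a log concave function. So by the Brascamp--Lieb variance inequality, the conditioned form is also nonnegative on all $\chi$ supported in $I$.

The tent $\chi_I$ is a combination, with weights $\frac12,1,\frac12$, of three tents $\chi_J$ of half the length. Since conditioning reduces variance on average,
\begin{equation}\label{eqn:h}
0\le h_I[v]\le\frac{2|v|^2}{|I|},\qquad\mathcal D(\chi_I)\le\E_xh_I[v],\qquad h_I\le2\sum_J\E(h_J\,|\,X_a,X_b).
\end{equation}
The quantities $\mathcal D$ and $h_I$ involve only finitely many times, so they converge in the Dirichlet limit.

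\begin{prop}\label{prop:h}
Let $\Om$ be a convex domain with $n\le5$. Let $x\in K_M$, $\|v\|\le1$ and $r\ge C_0L_1$, and let $I$ be $[t,3t]$ or $[2t,4t]$. Then
\[
\E_xh_I[v]\le C\sum_j\min(r/L_j,L_j/r)^{1/20}+C\min(q,1/q)^{1/4},\qquad q=\frac{r^2L_5}{L_2L_3L_4},
\]
where the last term is present only for $n=5$.
\end{prop}

\begin{proof}{Theorem \ref{thm:five}}
Let $x\in K_M$ and $\|v\|\le1$. Let $\chi^t$ vanish up to time $t$, rise linearly to $1$ at time $2t$, and then stay constant. We have $\chi^t-\chi^{2t}=\chi_{[t,3t]}+\frac12\chi_{[2t,4t]}$ and $\mathcal D(\chi^t)\le|v|^2/t$. Put $t_0=(C_0L_1)^2$ and sum over $t=2^kt_0$, $k\ge0$. Since $\sqrt{\mathcal D}$ is a seminorm, \eqref{eqn:h} and Proposition \ref{prop:h} give $\mathcal D(\chi^{t_0})\le C$.

For a regular potential, take the minimiser in \eqref{eqn:D} with $T=2t_0$. It satisfies
\[
\E_x\big(H(X_T)[\xi_T]+|\xi_T-v|^2/2T\big)\le\mathcal D(\chi^{t_0}).
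\]
On $B=B(x,cL_1)$, Proposition \ref{prop:ell} gives $|\nabla w|\le C/L_1$ and $\tr H\le\la-\mu_0+|\nabla w|^2\le CL_1^{-2}$. With Lemma \ref{lem:heat}(b), this shows that the average of $H[v]$ over $B$ is at most $C\mathcal D(\chi^{t_0})$. This inequality passes to the Dirichlet limit, where $\mathcal A(H[v])=2|Hv|^2\ge0$ in $B$. The local maximum principle \cite[Theorem 9.20]{GT} now gives $H(x)[v]\le C$.

This is the Hessian bound. It gives $w(x)\le C\|x-x^*\|^2$ on $K_1$, and hence the inner inclusion. It also gives $|\pa_ew|\le C\sqrt\eps\,\|e\|$ on $\Om_{1-\eps}$. The last assertion then follows from $-\pa_e^2u=u\,(H[e]-(\pa_ew)^2)$ and Theorem \ref{thm:all}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:U}}

Let $\vphi>0$ solve $P_t(G\vphi)=\kappa\vphi$ with $\int G\vphi^2d\nu=1$, and put $\Psi=G\vphi$. To $U^i_r(x)$ we attach the $t$-periodic Markov process $\QQ$ whose density on $[0,Nt]$ with respect to $\PP_\nu$ is
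\[
\kappa^{-N}\vphi(X_0)\vphi(X_{Nt})\prod_{k=0}^NG(X_{kt}).
\]
On $[0,s]$ with $s<t$, its density is $\kappa^{-1}\Psi(X_0)P_{t-s}\Psi(X_s)$. Within a period it is the diffusion of Property \ref{pr:var} with $W=w-\log P_{t-s}\Psi$, which is convex with bounded Hessian. At each time $kt$ this Hessian drops by $20\Pi_i/t$.

Since $\kappa$ is simple and isolated, analytic perturbation theory shows that $U_r^i$ is smooth, and that
\[
tD^2U^i_r(x)[v]=\frac{20}t|\Pi_iv|^2-\lim_{N\to\infty}\frac1N\Var_\QQ\Big(\frac{20}t\sum_{k=1}^N\Pi_iv\cdot X_{kt}\Big).
\]
Conditioning on $X_0$ changes the variance by $O(1)$. Apply \eqref{eqn:var}, with the jumps of the Hessian included in \eqref{eqn:ric}. This gives
\begin{equation}\label{eqn:U}
tD^2U^i_r(x)[v]=\lim_{N\to\infty}\frac1N\min_{\xi_0=0}\E_\QQ\Big(\int_0^{Nt}\mathcal C(\xi)+\frac{20}t\sum_{k=1}^N|\Pi_i(\xi_{kt}-v)|^2+H_{Nt+}[\xi_{Nt}]\Big).
\end{equation}
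In particular $0\le D^2U_r^i\le20r^{-4}$ and $D^2U_r>0$. Whenever $i\ge1$ below, we assume that the scale is at least $C_0L_i$, with $C_0$ large.

\begin{claim}\label{cl:1}
If $x$ is admissible, then $c\le\kappa\le1$, and for $t/2\le s\le t$,
\[
ce^{-4|y-x|^2/t}\le\sqrt{m(r)}\,P_s\Psi(y)\le Ce^{|y-x|^2/t}.
\]
The same bounds therefore hold for $\sqrt{m(r)}\,\vphi$.
\end{claim}

\begin{proof}{Claim \ref{cl:1}}
Test with the indicator of $B(x,Cr)$ and use Lemma \ref{lem:heat}(b). This gives $\kappa\ge c$. Since $\|\Psi\|_2\le1$, the same lemma gives the upper bound, and the spectral theorem gives $\|\vphi\|_2+r\|\nabla\vphi\|_2\le C$.

For the lower bound it is enough to show that $\int_{B(x,Cr)}G\vphi^2d\nu\ge\frac12$. Indeed, the upper bound then gives $\int_{B(x,Cr)}\Psi\,d\nu\ge c\sqrt{m(r)}$, and we conclude by Lemma \ref{lem:heat}(b). The region $|\Pi_i(y-x)|\ge Cr$ contributes at most $\frac14$ to $\int G\vphi^2d\nu$, which settles the case $i=0$.

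For $i\ge1$, let $z=y-\Pi_iy$, take $\bar x\in K_M$ within $Mr$ of $x$, and let $d=(r^2+|y-\bar x|^2)^{1/2}$. Then
\[
2\int\vphi^2\,\frac{(y-\bar x)\cdot\nabla w}d\,d\nu=\int\operatorname{div}\Big(\vphi^2\,\frac{y-\bar x}d\Big)d\nu\le\frac Cr .
\]
Also $(y-\bar x)\cdot\nabla w\ge w-M\ge c|z|/L_i-C$. So the region where $|z|\ge r$ and $|\Pi_i(y-x)|\le Cr$ contributes at most $CL_i/r\le\frac14$.
\end{proof}

The cost $\mathcal C$ is nonnegative and is the same for all these processes. This lets us move a variation from one process to another.

\begin{claim}\label{cl:2}
Let $x$ be admissible at scale $R$, let $T=R^2$ and $D>D^2U^i_R(x)[v]$, and fix a constant $M_1$. The process $\QQ$ of $U_R^i(x)$ has a variation $\xi$ on $[0,T]$ with $\E_\QQ\sup|\Pi_i(\xi-v)|^2\le CT^2D$ and, for each $r\le R/4$,
\[
\E_\QQ\int_0^{T/4}1_{K_M\cap B(x,MR)}(X_s)\sup_{|x'-X_s|\le M_1r}D^2U_r(x')[\xi_s]\,ds\le CTD .
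\]
\end{claim}

\begin{proof}{Claim \ref{cl:2}}
Take the minimiser in \eqref{eqn:U} for large $N$. Choose a period that contributes at most $TD$, and translate it to $[0,T]$. Then $\E_\QQ\int_0^T\mathcal C(\xi)\le TD$, and the first assertion follows from Cauchy--Schwarz.

Condition on the past $\mathcal F_s$, where $s\le T/4$ and $X_s=y\in K_M\cap B(x,MR)$. By Lemma \ref{lem:heat}(b) and Claim \ref{cl:1}, the path on $[s+t,s+3t]$ has density with respect to $\PP_\nu$ equal to
\[
k_t(y,X_{s+t})\frac{P_{T-s-3t}\Psi(X_{s+3t})}{P_{T-s}\Psi(y)}\ge\frac c{m(r)}\exp\Big(-\frac{|X_{s+t}-y|^2+|X_{s+3t}-y|^2}t\Big).
\]
Two periods of the process $\QQ'$ of $U_r(x')$ have density at most
\[
Cm(r)^{-1}\exp\big(-9(|X_0-x'|^2+|X_{2t}-x'|^2)/t\big).
\]
So the second law is at most $C$ times the first.

Let $\bar\xi$ be the conditional expectation of $\xi$ given the path on $[s+t,s+3t]$. By the Markov property it is a nonanticipating functional of that path, and by Jensen's inequality it costs no more than $\xi$. Evaluate this functional on the piece $[(k-1)t,(k+1)t]$ of a $\QQ'$-path, and call the result $\bar\xi^k$. Use $\sum_{k=1}^{N-1}\chi_{[(k-1)t,(k+1)t]}\bar\xi^k$ in \eqref{eqn:U}, with $\xi_s$ in place of $v$. The tents sum to $1$ except in the first and last periods, and $|\xi_{s'}-\xi_s|^2\le3t\int_s^{s+3t}|\dot\xi|^2$ for $s'\in[s,s+3t]$. Hence
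\[
tD^2U_r(x')[\xi_s]\le C\,\E_\QQ\Big(\int_s^{s+3t}\mathcal C(\xi)\,\Big|\,\mathcal F_s\Big).
\]
Integrating in $s$ proves the claim.
\end{proof}

Apply Claim \ref{cl:2} with $R=4r$. After enlarging $M$, the indicator has expectation at least $c$, so we can select one time and one path. Using $D^2U_r\le20r^{-4}$, we obtain, for admissible $x$ and $|x'-x|\le Mr$,
\begin{equation}\label{eqn:har}
\min_{\Pi_iv'=\Pi_iv}D^2U_r(x')[v']\le CD^2U^i_{4r}(x)[v],\qquad\text{and so}\qquad D^2U_r(x')\le CD^2U_{4r}(x).
\end{equation}

\begin{claim}\label{cl:3}
If $i\ge1$ and $C_0L_i\le r\le16C_0L_{i+1}$, then $|\nabla U^i_r|\le CL_{i+1}^{-3}$ on $K_M$.
\end{claim}

\begin{proof}{Claim \ref{cl:3}}
Here $\kappa$ depends only on $y_0=\Pi_ix$. Let $\kappa_0$ and $g$ be the top eigenvalue and the $L^2$-normalised eigenfunction of $G^{1/2}e^{t\Delta}G^{1/2}$ on $\R^{n-i}$, with $G$ centred at $0$. The function $g$ is even, and $\kappa_0$ depends only on $n-i$. Apply the Trotter formula to $-\Delta_y$ and $-\Delta_z+V-\la\ge-CL_{i+1}^{-2}$. This gives $\kappa\le\kappa_1:=\kappa_0\exp(Ct/L_{i+1}^2)$.

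Next put $f=G^{1/2}g$. For every $y_0$,
\[
\kappa(y_0)\int g(y-y_0)^2d\nu\ge\langle f(\cdot-y_0),P_tf(\cdot-y_0)\rangle_\nu .
\]
The spectral theorem and Jensen's inequality give $\langle e^{ip\cdot y},P_te^{ip\cdot y}\rangle_\nu\ge e^{-t|p|^2}$. Integrating in $y_0$ and using Plancherel's theorem, we find that
\[
\int\kappa\,d\tilde\nu\ge\int|\hat f(p)|^2e^{-t|p|^2}dp=\kappa_0,\qquad\tilde\nu=g^2*(\Pi_i)_*\nu .
\]
Hence $\int(1-\kappa/\kappa_1)\,d\tilde\nu\le Ct/L_{i+1}^2$, with a nonnegative integrand.

Let $y_0\in\Pi_iK_{M'}$. By convexity, $\kappa\le\kappa(y_0)$ on a half-space through $y_0$, and this has $\tilde\nu$-measure at least $c$ by \eqref{eqn:half}. So $1-\kappa(y_0)/\kappa_1\le Ct/L_{i+1}^2$. As $\kappa(y_0)\ge c$, the oscillation of $U^i_r$ on $K_{M'}$ is at most $CL_{i+1}^{-2}$. The claim follows by convexity.
\end{proof}

We write
\[
\delta^2_vU(x)=U(x+v)+U(x-v)-2U(x)=\int_{-1}^1(1-|\tau|)D^2U(x+\tau v)[v]\,d\tau .
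\]
For convex $U$ this is an even convex function of $v$ that vanishes at $0$.

\begin{claim}\label{cl:4}
Let $i\ge1$, $C_0L_i\le r\le R/16$ and $R\le16C_0L_{i+1}$. If $x\in K_M$ and $\|v\|\le c$, then
\[
\int_{K_M\cap B(x,R)}\min\{\delta^2_{v'}U_r(y):\Pi_iv'=\Pi_iv,\ \|v'\|\le C\}\,d\nu(y)\le Cm(R)\,\delta^2_vU_R(x).
\]
\end{claim}

\begin{proof}{Claim \ref{cl:4}}
Let $\bar U(y)$ be the minimum of $U_{4r}$ on $y+\ker\Pi_i$. We first locate the minimiser $\hat y$ for $y\in K_{M'}$. At a centre $x'$, the gradient of $U_{4r}$ is a positive multiple of $x'-\int y'G\vphi^2d\nu(y')$. Suppose that $x'\in y+\ker\Pi_i$ and $|x'-\Pi_ix'|\le r$. For $l\le i$, the $l$-th component of the integral is $O(L_l)$, by Claim \ref{cl:1} and \eqref{eqn:nu}. So for large $C_0$ the gradient points outward on the boundary of this disc, and $\hat y$ lies inside it. Therefore $\|\hat y\|\le C$ and $|\hat y-y|\le CL_i$. Also
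\[
D^2\bar U(y)[v]=\min_{\Pi_iv'=\Pi_iv}D^2U_{4r}(\hat y)[v'].
\]
By \eqref{eqn:har}, $\Delta\bar U\le C\Delta U^i_{16r}$ on $K_{M'}$.

Let $\tilde U$ be the infimal convolution of $U^i_{16r}$ with $CL_{i+1}^{-3}|\cdot|$. It is a convex $C^{1,1}$ function of $\Pi_iy$ with Lipschitz constant $CL_{i+1}^{-3}$. By Claim \ref{cl:3} it equals $U^i_{16r}$ near $K_{M'}$. Put $a=1_{K_{M'}}\Delta\bar U$ and $T=R^2$. It\^o's formula for $\tilde U$ and Lemma \ref{lem:heat}(a) give, for $y$ admissible at scale $R$,
\begin{equation}\label{eqn:kato}
\E_y\int_0^Ta(X_s)\,ds\le CL_{i+1}^{-3}(R+R^2/L_{i+1})\le C/T .
\end{equation}

Now let $x_1\in K_{M'}$, and take $\QQ$, $\xi$ and $D$ from Claim \ref{cl:2} for $U_R(x_1)$ and $v$. Let $\sigma$ be the smaller of $T/4$ and the exit time from $B(x_1,C_1R)$. Up to time $\sigma$, the density of $\QQ$ is comparable to $1/m(R)$. So \eqref{eqn:kato} gives $\E_\QQ(\int_s^\sigma a\,|\,\mathcal F_s)\le C/T$ on $\{s<\sigma\}$. Integrating by parts against the running maximum of $|\xi-v|^2$, we get
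\[
\E_\QQ\int_0^\sigma a(X_s)|\xi_s-v|^2ds\le\frac CT\,\E_\QQ\sup|\xi-v|^2\le CTD .
\]
On $K_{M'}$ we have $D^2\bar U(y)[v]\le2D^2U_{4r}(\hat y)[\xi]+2a(y)|\xi-v|^2$. With Claim \ref{cl:2}, this gives $\E_\QQ\int_0^\sigma(1_{K_{M'}}D^2\bar U[v])(X_s)\,ds\le CTD$.

Take $C_1$ large. By reversibility and Lemma \ref{lem:heat}(a), $\QQ(X_s\in dy,\ s<\sigma)\ge cm(R)^{-1}d\nu(y)$ on $B(x_1,R)$ for $s<T/4$. Thus
\[
\int_{K_{M'}\cap B(x_1,R)}D^2\bar U[v]\,d\nu\le Cm(R)D^2U_R(x_1)[v].
\]
Put $x_1=x+\tau v$ and integrate against $1-|\tau|$. By \eqref{eqn:nu}, we obtain
\[
\int_{K_M\cap B(x,R)}\delta_v^2\bar U\,d\nu\le Cm(R)\,\delta^2_vU_R(x).
\]

Finally, write the minimisers associated with $y\pm v$ as $y^0\pm v'$. Then $\Pi_iv'=\Pi_iv$, $\|v'\|\le C$, and $\delta^2_{v'}U_{4r}(y^0)\le\delta^2_v\bar U(y)$. The segment joining them is admissible, and $|y^0-y|\le Cr$. So \eqref{eqn:har} gives $\delta^2_{v'}U_r(y)\le C\delta^2_{v'}U_{4r}(y^0)$.
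\end{proof}

We can now prove the proposition. For $l\ge j$ let
\[
\mathcal V_{jl}=\{v:\Pi_{j-1}v=L_je_l,\ \|v\|\le C_2\}.
\]
We assert that if $4r<C_0L_j$, then for a large constant $C_2$ and all small $\theta$,
\begin{equation}\label{eqn:avg}
\int_{K_{M'}\cap B(x,L_j)}\min_{v\in\mathcal V_{jl}}\delta^2_{\theta v}U_{4r}\,d\nu\le Cm(L_j)L_j^{-2}.
\end{equation}
To see this, let $r_0=4r$. If $C_0L_i\le r_k<C_0L_{i+1}$ with $i<j$, let $r_{k+1}=16C_0L_{i+1}$. After at most $n$ steps we stop at a scale comparable to $L_j$. At that scale $\delta^2_{\theta L_je_l}U\le CL_j^{-2}$ everywhere. Let $S_k$ be the integrand in \eqref{eqn:avg} at scale $r_k$, with its own constants $C_2$ and $\theta$. These are chosen in decreasing order of $k$: first $C_2$ large, and then $\theta$ small enough for Claim \ref{cl:4} to apply. Integrating that claim over its centre and using Fubini's theorem gives, for any level $M$ and any radius $d$,
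\[
\int_{K_M\cap B(x,d)}S_k\,d\nu\le C\int_{K_{M'}\cap B(x,d+r_{k+1})}S_{k+1}\,d\nu .
\]
Iterating proves \eqref{eqn:avg}. The levels that occur depend only on $n$ and $M$, and $C_0$ is chosen for the largest of them.

Fix $\theta$ with $\theta C_2$ small, and set
\[
A_j=\max_{l\ge j}\min_{v\in\mathcal V_{jl}}\delta^2_{\theta v/2}U_r(x).
\]
Let $v_{jl}$ attain these minima. We show by induction on $j$ that $r^2A_j\le C\alpha_j$. If $4r\ge C_0L_j$, then $\alpha_j=1$, and this follows from $D^2U_r\le20r^{-4}$.

Otherwise put $g_l=v_{jl}$ for $l\ge j$. For $i<j$, let $g_i$ be whichever of $\min(1,A_j/A_i)v_{ii}$ and $\rho_iL_ie_i$ has the larger $i$-th coordinate. These vectors form a triangular matrix. So the parallelepiped $\{x+\sum s_lg_l:|s_l|\le\theta/8n\}$, which lies in $K_{M'}\cap B(x,L_j)$, has $\nu$-measure at least $cm(L_j)p$, where
\[
p=\prod_{i<j}\max\big(\rho_i,\min(1,A_j/A_i)\big).
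\]
Each of its points has the form $x+h+b$ with $|b|\le r$ and $\delta^2_hU_r(x)\le A_j/4$. By \eqref{eqn:avg}, at one such point and for every $l\ge j$, some $v\in\mathcal V_{jl}$ satisfies $\delta^2_{\theta v}U_{4r}(x+h+b)\le C/(pL_j^2)$. By \eqref{eqn:har}, the same bound holds for $\delta^2_{\theta v}U_r(x+h)$.

The point $x\pm\theta v/2$ is the midpoint of $x+h\pm\theta v$ and $x-h$. Hence
\[
\delta^2_{\theta v/2}U_r(x)\le\tfrac12\delta^2_{\theta v}U_r(x+h)+\delta^2_hU_r(x)\le\frac C{pL_j^2}+\frac{A_j}4 .
\]
Thus $r^2A_jp\le C\rho_j^2$. If $r^2A_j\ge\alpha_j$, the induction hypothesis gives $p\ge c\prod_{i<j}\max(\rho_i,\alpha_j/\alpha_i)$, and then \eqref{eqn:alpha} gives $r^2A_j\le C\alpha_j$. This completes the induction.

Apply \eqref{eqn:har} on the part of the segment $x\pm\theta v_{jj}/2$ within distance $r$ of $x$. We get $\rho_jD^2U_{r/4}(x)[v_{jj}]\le CA_j$. Replacing $r$ by $4r$ proves the proposition for $r\le L_j$. For $r\ge L_j$, take $v_j=L_je_j$. \hfill$\Box$

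\subsection{Proof of Proposition \ref{prop:h}}

Let $R\ge C_0L_1$, and let $J=[a,b]$ have length at most $R^2/2$. Take $v_j$ from Proposition \ref{prop:U} at scale $R$. We first show that
\begin{equation}\label{eqn:win}
\E_\nu\big(h_J[v_j];\ X_a,X_b\in B(x,R)\big)\le Cm(R)\frac{R^2}{|J|}\gamma_j(R).
\end{equation}
It suffices to do this for regular potentials, and with $a=0$. On $J$, the process $\QQ$ of $U_R(x)$ has the same bridges as $\PP_\nu$. On the event in question its density is at least $c/m(R)$. Let $\xi$ be the variation chosen in the proof of Claim \ref{cl:2}. The last part of Property \ref{pr:var}, applied to $\chi_J\xi$, gives
\[
\E_\QQ h_J[v_j]\le\E_\QQ\int_J\big(2\mathcal C(\xi)+\dot\chi_J^2|\xi-v_j|^2\big)\le C\frac{R^4}{|J|}D^2U_R(x)[v_j].
\]
This proves \eqref{eqn:win}. From now on we work in the Dirichlet limit.

The restriction $n\le5$ enters through \eqref{eqn:alpha}. Since $r\ge L_1$, we have $\rho_1=\alpha_1=1$. Keeping one term from each maximum gives
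\begin{gather*}
\alpha_2=\rho_2^2,\qquad\alpha_3\le\min(\rho_3^2/\rho_2,\ \rho_2\rho_3),\\
\alpha_4\le\frac{\rho_4^2}{\rho_2\rho_3},\qquad\alpha_4^2\le\frac{\rho_4^2\alpha_3}{\rho_2},\qquad\alpha_4^3\le\rho_4^2\alpha_2\alpha_3\le\rho_2^3\rho_3\rho_4^2 .
\end{gather*}
So, when $r\le L_j$, we have $\gamma_2=\rho_2$, $\gamma_3\le\rho_3^{1/2}$ and $\gamma_4\le\min(\rho_4/\rho_3^2,\rho_3^{1/2})\le\rho_4^{1/5}$. In the same way, for $r\le L_5$,
\[
\gamma_5\le\frac{\rho_5}{\rho_2\rho_3\rho_4},\qquad\gamma_5^2\le\frac{\alpha_4}{\rho_2\rho_3}\le\frac{\rho_4}{\rho_2^2},\qquad\gamma_5^3\le\frac{\alpha_3\alpha_4}{\rho_2\rho_5}\le\frac{\rho_3\alpha_4}{\rho_5}.
\]
The first two give $\gamma_5^5\le\rho_5/\rho_2^5$. The last two give $\gamma_5^8\le\alpha_4^3\rho_3/(\rho_2\rho_5^2)\le(\rho_2\rho_3\rho_4/\rho_5)^2$. Hence
\begin{equation}\label{eqn:g5}
\gamma_5\le\rho_5^{1/5}/\rho_2,\qquad\text{and}\qquad\gamma_5\le\min(q^{1/4},1/q)\quad\text{if }r\le L_2 .
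\end{equation}
Put $N=1/\rho_2$. Call $r$ \emph{critical} if $n=5$ and $N\ge\max(N_0,\rho_5^{-1/10})$, where $N_0$ is a large constant.

\medskip\noindent\emph{Noncritical scales.} Here $\gamma_j\le C\rho_j^{1/10}$ whenever $r\le L_j$. For such $j$, let $K=2\rho_j^{-1/280}$, and use \eqref{eqn:win} with $R=Kr$. By Lemma \ref{lem:heat}(a), (c) and \eqref{eqn:h},
\[
\E_xh_I[v_j]\le CK^{2n+4}\gamma_j(r)+C\rho_j^{-2}e^{-cK^2}\le C\rho_j^{1/20}.
\]
If $r\ge L_j$, take $v_j=L_je_j$, so that $h_I[v_j]\le L_j^2/r^2$. The vectors $v_j$ are triangular, and $v$ is a combination of them with bounded coefficients. This proves the proposition in this case.

\medskip\noindent\emph{Critical scales.} Now no loss in \eqref{eqn:g5} is affordable. Let $\gamma=\sum_j\gamma_j(r)\ge1/N$, and write $h_J=h_J[v]$. It is enough to show that $\E_xh_I\le C\gamma$. Note that $|v|/r\le N^{10}$ and $m(r)\ge N^{-40}$.

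Since $\la\ge Q(e_1)\ge cL_1^{-2}$, the domain lies in a slab of width $CL_1$. This slab contains $E$. Therefore
\begin{equation}\label{eqn:slab}
|y_1-y_1'|\le CL_1\big(1+|\Pi_1(y-y')|/L_2\big)\qquad\text{for }y,y'\in\Om .
\end{equation}
In particular, all points of $\mathcal G=\Om\cap B(x,cL_2)$ are admissible. Put
\[
\omega(y)=\frac{e^{-|y-x|/r}}{m(r)},\qquad d_{[a,b]}=\frac{|\Pi_1(X_b-X_a)|}r .
\]
For $2^k\le2\sqrt N$ and $J=[a,b]$ of length $2t4^{-k}$, define
\[
B_k=\E_\nu\big(h_J\,\omega(X_a)\,e^{(2^k-1)d_J}\big).
\]
By \eqref{eqn:h} and the Lyons--Zheng bound, $B_k\le N^C$. Summing \eqref{eqn:win} over $j$ and over $R=2r,4r,8r,\dots$, and using \eqref{eqn:slab}, we also have
\begin{equation}\label{eqn:good}
\E_\nu\big(h_J\,\omega(X_a)\,e^{-d_J}\big)\le C4^k\gamma .
\end{equation}

Apply the subdivision inequality in \eqref{eqn:h} twice. This replaces $h_J$ in $B_k$ by nine terms $h_{J'}$, where $J'=[a',b']\subset J$ has a quarter of the length. The event that $X_{a'}$ or $X_{b'}$ lies outside $\mathcal G$ contributes at most $N^Ce^{-cN}\le C\gamma$, by the decay of $\omega$ and the Lyons--Zheng bound. Off this event we use \eqref{eqn:slab} to write
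\[
\omega(X_a)e^{(2^k-1)d_J}\le C\omega(X_{a'})e^{(2^k-1)d_{J'}}\,e^{(2^k+C)d_{[a,a']}}\,e^{2^kd_{[b',b]}} .
\]
Given $(X_{a'},X_{b'})$, the last two factors are independent. By reversibility, each involves an increment of the process started in $\mathcal G$. The Brownian part of $d$ is Gaussian at scale at most $C2^{-k}$. By Lemma \ref{lem:heat}(a), its drift part has exponential tails at scale $1/N$. Since $2^k\le2\sqrt N$ and $N\ge N_0$, both factors have bounded conditional expectation.

Cauchy--Schwarz and \eqref{eqn:good} now give $B_k\le C2^k(\gamma B_{k+1})^{1/2}+C\gamma$. Hence
\[
1+B_k/\gamma\le C2^k(1+B_{k+1}/\gamma)^{1/2}.
\]
Iterating until $2^k\ge\sqrt N$, we obtain $B_0\le CN^{C/\sqrt N}\gamma\le C\gamma$. Finally, Lemma \ref{lem:heat}(a), (c) give
\[
\E_xh_I\le CB_0+CN^{20}e^{-cN^2}\le C\gamma . \tag*{$\Box$}
\]

\section{Failure of stabilisation in dimension six and higher}\label{sec:six}

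In this section we prove Theorem \ref{thm:six}. We use a potential with a crease that is too short to affect $L(e)$, but long enough to dominate the Hessian at the maximum. Let $\ell>0$ be small and $L=\ell^{-(n-1)/2}$. For $x=(z,s)\in\R^{n-2}\times\R$, set
\[
V(x)=\max\big(|z|,\ \ell+\ell|s|/L\big).
\]
Let $\psi$ be the ground state of $-\Delta+V$, with eigenvalue $\la_V$. It is even in each variable and log concave, and we normalise it by $\psi(0)=\max\psi=1$.

Let $\phi_0$ be the ground state of $-\Delta_z+|z|$, with eigenvalue $\la_0>0$. For $|s|\le L$ we have $0\le V-|z|\le2\ell\,1_{\{|z|\le2\ell\}}$. Testing with $\phi_0(z)\cos(\pi s/2L)$ on $|s|\le L$ gives
\begin{equation}\label{eqn:ex1}
\la_0\le\la_V\le\la_0+CL^{-2}+C\ell^{n-1}\le\la_0+CL^{-2}.
\end{equation}

Consider the half ball $\{|x|<\ell,\ s>0\}$. There $V\le\la_V$ and $\pa_sV=\ell/L$, and interior estimates give $\psi\ge\frac12$. The function $g=-\pa_s\psi\ge0$ therefore satisfies
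\[
-\Delta g=\psi\,\pa_sV+(\la_V-V)g\ge\ell/2L .
\]
The barrier $b=s(\ell^2-|x|^2)/(4(n+1)L)$ vanishes on the boundary of the half ball, and $-\Delta b=s/2L\le\ell/2L$. So $g\ge b$. Integrating along the $s$-axis gives
\begin{equation}\label{eqn:ex2}
\psi(0,\ell/2)\le1-2\eps,\qquad\text{where }\eps=c\,\ell^4/L=c\,\ell^{(n+7)/2}.
\end{equation}

We transfer this to the thin convex domain
\[
\Om=\big\{(x,y)\in\R^{n-1}\times\R:|y|<\tfrac\pi2\eta\,\big(1-\tfrac12\eta^2V(x)\big)\big\},
\]
letting $\eta\to0$ with $\ell$ fixed. The vertical segment over $x$ has first eigenvalue at least $\eta^{-2}+V(x)$. Testing with a function in $C_c^\infty(\R^{n-1})$ times the first vertical mode gives $\la\le\eta^{-2}+\la_V+o(1)$. So the $L^2$-normalised multiples $\tilde u$ of $u(x,\eta\tau)$ satisfy
\[
\int|\nabla_x\tilde u|^2+V\tilde u^2\le\la_V+o(1),\qquad\int(\pa_\tau\tilde u)^2\le1+o(1).
\]
By compactness and the uniqueness of ground states, $\tilde u$ converges in $H^1$ to a multiple of $\psi(x)\cos\tau$, and $\la-\eta^{-2}\to\la_V$. Log concavity makes the convergence locally uniform in $|\tau|<\pi/2$. Since $x^*=0$ by symmetry, $u(x,0)\to\psi(x)$.

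Let $e$ and $e'$ be the directions of $s$ and $y$, and take $\eta$ small. Since $V\ge|z|$, we have $\mu(e)\ge\eta^{-2}+\la_0$. So \eqref{eqn:ex1} gives $L(e)\ge cL$. By \eqref{eqn:ex2}, $\frac12\ell e\notin\Om_{1-\eps}$, while
\[
\ell=\ell^{(n+1)/2}L\le C\eps^{\frac{n+1}{n+7}}L(e).
\]
On the other hand, $L(e')\le Q(e')^{-1/2}\le C\eta$, and $|D^2u|\le C\eta^{-2}$ on $B(0,\eta)$. Thus $c\sqrt\eps\,L(e')e'\in\Om_{1-\eps}$. This proves Theorem \ref{thm:six}. \hfill$\Box$

\medskip
It remains to check that \eqref{eqn:13} is sharp. The first inequality is an equality for a box with $e$ along an edge. For the second, take the thin limit above in the plane with $V(s)=|s|$, so that $\Om$ is a rhombus. Then $\mu(e)=\eta^{-2}$ and $\la-\mu(e)\to\la_V$, while $Q(e)\to\int(\psi')^2/\int\psi^2=\la_V/3$ by the virial identity. Products with a cube give examples in every dimension.

\end{document}
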